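\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\so}{\mathfrak{so}}
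\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\Zpb}{\overline{\Z}_p}

\title{Finiteness of Noether--Lefschetz Loci in Pencils over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_t$ be a Lefschetz pencil of surfaces of degree $d\ge 5$ in $\PP^3$. A conjecture of de Jong, which is a zero-dimensional case of the Zilber--Pink conjecture for variations of Hodge structure, predicts that only finitely many complex members of the pencil have Picard number greater than one. We prove this in every degree for almost all pencils over any number field having an unramified prime of residue degree at least $17$. In large degree we prove it for a set of pencils over $\Q$ of lower density at least $1-2^{-d^6}$. For every Lefschetz pencil over a number field we show that, for all but finitely many $p$, the exceptional parameters lie in a single finite extension of $\Q_p$. The proofs are $p$-adic, and need no bound on the heights of the parameters or on the degrees of the extra curves.
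\end{abstract}

\tableofcontents

\section{Introduction}

Let $F,G$ be forms of degree $d$ in four variables such that the surfaces $X_t=\{F+tG=0\}$ form a Lefschetz pencil. The parameters $t\in\PP^1(\C)$ for which $X_t$ is smooth of Picard number at least two make up the \emph{Noether--Lefschetz locus} of the pencil. For $d=4$ this set is dense. In general a primitive class is algebraic when its pairings with $g=\binom{d-1}{3}$ holomorphic forms vanish, so for $d\ge5$ one is solving at least four equations in one unknown. The Zilber--Pink conjecture of \cite{BKU1} therefore contains the following statement, which is attributed to de Jong in \cite[\S3]{BKU2}.

\begin{conj}[de Jong]\label{conj}
For $d\ge5$ the Noether--Lefschetz locus of a Lefschetz pencil is finite.
\end{conj}

Special subvarieties of positive period dimension are detected by their monodromy. This is what allows Urbanik \cite{Urb} to compute with them, and Baldi, Klingler and Ullmo \cite{BKU1} to prove the geometric part of the Zilber--Pink conjecture. Special points have no monodromy, and Conjecture \ref{conj} is singled out in \cite{BKU2} as a problem beyond those methods. A very general pencil has empty Noether--Lefschetz locus for dimension reasons, but this discards countably many subvarieties of the space of pencils, which might contain all of its algebraic points. As far as we know, the conjecture was not known for any pencil defined over $\overline{\Q}$. Our main result is the following.

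\begin{thm}\label{main}
Let $d\ge5$.
\begin{itemize}
\item[(i)] Let $K$ be a number field in which some unramified rational prime has a factor of residue degree at least $17$ (for $d\ge16$, at least $7$). Regard the pairs $(F,G)$ with coefficients in $K$ as a vector space over $\Q$. Then Conjecture \ref{conj} holds for all pairs outside the zero set of a nonzero polynomial on this space.
\item[(ii)] There is an absolute constant $d_0$ such that for $d\ge d_0$, the pairs $(F,G)$ with coefficients in $\Z$ for which Conjecture \ref{conj} holds have lower density at least $1-2^{-d^6}$, when ordered by the size of their coefficients.
\end{itemize}
\end{thm}

Part (i) applies for instance to $K=\Q(\zeta_{19})$. In both parts the finiteness concerns all complex parameters, with no restriction on their degree over $\Q$. We do not prove Conjecture \ref{conj} for every pencil; the obstruction is explained in \S\ref{introapp}.

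Theorem \ref{main} follows from two results on arbitrary one-parameter families of surfaces. Throughout, $p$ is an odd prime and $k$ is a finite unramified extension of $\Q_p$.

\begin{defn}\label{good}
A \emph{good family} over $\cO_k$ consists of a smooth curve $\cC/\cO_k$ with geometrically connected fibres, a smooth proper morphism of algebraic spaces $\cX\to\cC$ whose geometric fibres $X_s$ are connected surfaces, and a line bundle on $\cX$ of positive self-intersection on the fibres. We call the orthogonal complement of this line bundle in $H^2$ \emph{primitive}, denote its rank by $b$, and require of the generic fibre that:
\begin{itemize}
\item[(a)] $g:=h^{2,0}\ge2$;
\item[(b)] the Zariski closure of the geometric monodromy on primitive cohomology contains $\SO_b$.
\end{itemize}
For a geometric point $s$ of $\cC$, let $N(s)$ be the primitive part of $\NS(X_s)\otimes\Qpb$. A \emph{Noether--Lefschetz point} is a point $s\in\cC(\Zpb)$ with $N(s)\ne0$, where $X_s$ is taken over $\Qpb$.
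\end{defn}

\begin{thm}\label{compact}
The Noether--Lefschetz points of a good family lie in a finite union of closed subdiscs of residue discs. Moreover they all lie in $\cC(\cO_L)$ for a single finite extension $L/\Q_p$.
\end{thm}

Both assertions fail for families of K3 surfaces, where $g=1$. To pass from Theorem \ref{compact} to finiteness we use the conjugates of a point over $\Q_p$, and for this we must know when two families are related.

\begin{defn}
Let $C,C'$ be curves in characteristic zero carrying families that satisfy (a) and (b) with the same $b$. A \emph{special correspondence} is an irreducible curve in $C\times C'$, dominating both factors, on whose normalization the connected algebraic monodromy group is smaller than $\SO_b\times\SO_b$.
\end{defn}

These are weakly special curves in the sense of \cite{Urb}. If $s\in\cC(\Zpb)$ reduces to $\bar s$, specialization embeds $N(s)$ in $N(\bar s)$.

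\begin{thm}\label{criterion}
Consider a good family with generic base $C$, a point $\bar s\in\cC(\overline{\F}_p)$, a subspace $E\subset N(\bar s)$, and elements $\tau_1,\dots,\tau_n$ of $\Gal(\Qpb/\Q_p)$ such that
\[ \dim E\le n(g-1)+1. \]
Let $S$ be an infinite set of points $s$ reducing to $\bar s$ with $N(s)\cap E\neq0$. Then for some $i\ne j$ there is a special correspondence in $\tau_iC\times\tau_jC$ containing $(\tau_is,\tau_js)$ for infinitely many $s\in S$.
\end{thm}

\subsection{Applications}\label{introapp}

Besides Theorem \ref{main}, we obtain a statement about every pencil and a finiteness criterion for individual pencils. We say that a pencil has \emph{Lefschetz reduction} at a prime if the discriminant of $t_0F+t_1G$, a binary form in $(t_0,t_1)$, has distinct roots modulo that prime. A Lefschetz pencil over a number field has Lefschetz reduction at all but finitely many primes.

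\begin{cor}\label{everypencil}
Consider a Lefschetz pencil of degree $d\ge5$ over a number field $K$, and an unramified prime $\mathfrak p$ of odd residue characteristic at which it has Lefschetz reduction. Its Noether--Lefschetz locus consists of algebraic points, and these all lie in a single finite extension of $K_{\mathfrak p}$. In particular the locus is finite modulo $\mathfrak p$ and contains only finitely many roots of unity.
\end{cor}

For surfaces of degree $d$ one has $b=6g+(d-1)(2d-3)$. Put $n_d=\lceil (b-1)/(g-1)\rceil$. Then $n_d\le17$ for $d\ge5$, and $n_d=7$ for $d\ge16$.

\begin{cor}\label{overQ}
Consider a pencil of degree $d\ge5$ over $\Z$ whose only special correspondence with itself is the diagonal. Suppose that it has Lefschetz reduction at an odd prime $p$. Suppose also that for all $f<n_d$ and $\bar t\in\PP^1(\F_{p^f})$, every eigenvalue of the $p^f$-Frobenius on the geometric N\'eron--Severi group of the minimal resolution of $X_{\bar t}$ has multiplicity at most $f(g-1)$. Then the Noether--Lefschetz locus of the pencil is finite.
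\end{cor}

Some hypothesis of this kind is needed for our method. If a member over $\F_p$ has more than $g$ independent primitive classes defined over $\F_p$, then the $g$ equations for lifting a class have a nonzero $\Q_p$-solution at every $\Z_p$-point of its residue disc. We cannot tell which of these solutions are rational.

\subsection{Prior Work}

The theorem of Cadoret and Tamagawa \cite{CT} implies that a pencil has finitely many Noether--Lefschetz points of each degree over the ground field. Maulik and Poonen \cite{MP} show that jumping loci of Picard numbers are $p$-adically nowhere dense, and Baldi, Binyamini and Urbanik \cite{BBU} that algebraic Hodge generic points are dense. None of these results bounds the whole locus. The Pila--Zannier strategy would require lower bounds for Galois orbits. For families of abelian varieties these come from isogeny estimates, which have no known analogue for divisors on surfaces of general type.

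The closest work in method is that of Dogra and Pandit \cite{DP} (see also Dogra and Saha \cite{DS}), who treat the Zilber--Pink conjecture inside abelian varieties by extending ideas of Raynaud \cite{Ray}, Coleman \cite{Col} and Buium \cite{Bui}. The plan of first proving finiteness modulo $p$, and then applying functional transcendence in each residue disc, comes from this line of work. There the first step uses the group law. We replace it by an auxiliary polynomial in the style of Siegel and Stepanov, and by an argument with Hodge--Tate decompositions over an imperfect residue field. The latter is in the spirit of the Sen theory of \cite{Ohk,He}. Playing a large residue degree against Frobenius eigenspaces is an idea of Lawrence and Venkatesh \cite{LV}. The jet argument in \S\ref{corrsec} follows \cite{Urb}, and the use of independence in \S\ref{Qsec} follows Poonen \cite{Poo}.

\section{Preliminaries on Good Families}

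Fix a good family, and write $C=\cC_k$. We normalize $\ord p=1$ and $|x|=p^{-\ord x}$, and take logarithms to base $p$. Put $W=W(\overline{\F}_p)$ and $\breve k=W[1/p]$, with Frobenius $\sigma$. For $s\in\cC(\Zpb)$, let $\mathfrak d_s$ be the different of $\breve k(s)/\breve k$.

\subsection{Horizontal Subspaces}

Let $\mathbb V$ be the primitive part of the relative $H^2$ with coefficients in $\Q_p(1)$. Let $(\cH,\nabla,F^\bullet)$ be its de Rham counterpart on $C$, with horizontal quadratic form $\Psi$. Because of the Tate twist we have $\cH=F^{-1}\supset F^0\supset F^1$, and both $F^1$ and $\cH/F^0$ have rank $g$. The monodromy is infinite, so the intersection form is indefinite and $\gr^0\cH\neq0$. Hence $b\ge5$ and $\Psi|_{F^0}\ne0$.

\begin{lem}\label{horiz}
Let $\mathcal T$ be a tensor construction on $\cH$, taken over $k(C)$.
\begin{itemize}
\item[(i)] Every horizontal subspace of $\mathcal T$ is stable under $\so(\cH)$.
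\item[(ii)] Let $\cK\supset k(C)$ be a differential field and $\mathcal M\subset F^j\mathcal T\otimes\cK$ a horizontal subspace. Then $\so(\cH)\mathcal M\subset F^j\mathcal T\otimes\cK$. If $\mathcal T=\cH$ and $j=0$, then $\mathcal M=0$.
\end{itemize}
\end{lem}

\begin{proof}
Over $\C$ a horizontal subspace defines a local subsystem, so (i) follows from Definition \ref{good}(b). For (ii), put $\mathcal M_0=F^j\mathcal T$, and let $\mathcal M_{i+1}$ be the kernel of the linear map $\mathcal M_i\to\mathcal T/\mathcal M_i$ induced by $\nabla$. This chain stabilizes at a horizontal subspace $\mathcal M_\infty$. Its formation commutes with extension to $\cK$, so $\mathcal M\subset\mathcal M_\infty\otimes\cK$. Now apply (i), and for the last claim use that $\cH$ is irreducible under $\so(\cH)$.
\end{proof}

\subsection{Crystalline Classes}\label{cryssec}

Theorem \ref{compact} is Zariski local on the special fibre of $\cC$. Until the end of \S\ref{gausssec} we therefore assume that $\cC$ is affine, with an \'etale map $T:\cC\to\mathbb G_m$. Put $\partial=d/dT$. Let $A$ be the affinoid algebra of the $p$-adic completion of $\cC$. Its supremum norm is multiplicative, and we call it the \emph{Gauss norm}. On the residue disc of $\bar s\in\cC(\overline\F_p)$ we use the coordinate $z=T-[T(\bar s)]$.

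The primitive part of relative crystalline cohomology gives a lattice in $\cH$ over $A$. After taking its reflexive hull and shrinking $\cC$, we may assume that this lattice is free. We fix a basis, and write $\|\cdot\|$ for the maximum norm in this basis. We use the following standard facts (see \cite[\S\S2--3]{BO}, and \cite{Ols} for algebraic spaces; the closed fibres of $\cX$ are projective, so the completions of $\cX$ along them are formal schemes).

\begin{itemize}
\item[(C1)] The matrix of $\nabla_\partial$ is integral. There is an integer $\alpha\ge1$ such that on every residue disc, the Tate-twisted Frobenius attached to the lift $z\mapsto z^p$ has a matrix $\Phi(z)$ with entries in $p^{-\alpha}W[[z]]$.
\item[(C2)] The crystalline Chern class of $\lambda\in N(\bar s)$ extends to a horizontal section $v_\lambda$ of $\cH$ on the open residue disc. The map $\lambda\mapsto v_\lambda$ is linear, and it is injective because it preserves the intersection form. If $\lambda$ has coefficients in $\Q_p$, then $v_\lambda$ is defined over a finite unramified extension depending only on $\bar s$, and $v_\lambda(z)=\Phi(z)\,v_\lambda^\sigma(z^p)$.
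\item[(C3)] If $s$ reduces to $\bar s$ and $\lambda\in N(s)$, then $v_\lambda(s)$ is the de Rham class of $\lambda$. In particular $v_\lambda(s)\in F^0$.
\end{itemize}

The constant $\alpha$ is independent of the disc, because changing the lift of Frobenius changes $\Phi$ by a Taylor series that preserves the lattice.

\begin{defn}
A sequence in $\cC(\Zpb)$ \emph{escapes} if every closed subdisc $\{\ord z\ge r\}$, $r>0$, of every residue disc contains only finitely many of its terms.
\end{defn}

There are countably many residue discs. So a set that lies in no finite union of closed subdiscs contains an escaping sequence.

\begin{lem}\label{escape}
If $(s_i)$ escapes and $h\in A$, then $|h(s_i)|$ tends to the Gauss norm of $h$.
\end{lem}

\begin{proof}
We may assume that $h$ has norm one. Then $|h|=1$ outside finitely many residue discs. On each of these discs, $|h(z)|=|z|^m$ for some $m$ when $|z|$ is close to $1$.
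\end{proof}

\section{Bounding the Different}

\subsection{Statement and Sketch of the Idea}

We prove Theorem \ref{compact} by showing that no sequence of Noether--Lefschetz points escapes. This section treats wild ramification.

\begin{prop}\label{different}
Along an escaping sequence of Noether--Lefschetz points, $\ord\mathfrak d_s$ is bounded.
\end{prop}

Let $v$ be the horizontal section attached to a class at $s$. We compare the growth of $v$ away from $s$ with the clustering of the conjugates of $s$. Frobenius shows that the growth is at most a fixed multiple of the clustering. On the other hand, since $g\ge2$, there is a polynomial in $v$ that vanishes at these conjugates to an order much larger than its degree. This shows that the growth is at least a much larger multiple of the clustering. Hence both are bounded.

\subsection{The Auxiliary Polynomial}

We view sections of $\Sym^M\cH^\vee$ as polynomial functions on $\cH$, and write $\partial$ for the induced derivation. Thus $\frac{d}{dz}Q(v)=(\partial Q)(v)$ for every horizontal section $v$.

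\begin{lem}\label{aux}
There are integers $M\ge1$, $\nu\ge(4\alpha+2)M$ and $J$, a section $Q$ of $\Sym^M\cH^\vee$ over $C$, and a nonzero $\Delta\in A$, such that:
\begin{itemize}
\item[(i)] $\partial^jQ$ vanishes on $F^0$ for $0\le j<\nu$;
\item[(ii)] $\max_{j\le J}|(\partial^jQ)(w)|\ge|\Delta(s)|\,\|w\|^M$ for all $s\in\cC(\Zpb)$ and $w\in\cH_s$.
\end{itemize}
\end{lem}

\begin{proof}
We work over $k(C)$ and clear denominators at the end. Consider the map
\[ \Sym^M\cH^\vee\longrightarrow \Sym^M(F^0)^\vee[\epsilon]/(\epsilon^\nu),\qquad Q\longmapsto\sum_{j<\nu}\frac{\epsilon^j}{j!}\,\partial^jQ|_{F^0}. \]
It is linear if $h\in k(C)$ acts on the target through $\sum_j\epsilon^j\partial^jh/j!$. Filtering by powers of $\epsilon$ shows that the target then has dimension $\nu\binom{M+b-g-1}{b-g-1}$. The source has dimension $\binom{M+b-1}{b-1}$. As $g\ge2$, the kernel is nonzero when $M=M_0$ is large and $\nu=(4\alpha+2)M_0$.

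Fix this $\nu$, and take a nonzero $Q$ satisfying (i) whose degree $M\le M_0$ is minimal. Clearly $M\ge1$. The form $\Psi$ does not divide $Q$: it is horizontal and nonzero on $F^0$, so the quotient would also satisfy (i).

For large $J$ the span of $Q,\dots,\partial^JQ$ is horizontal. By Lemma \ref{horiz}(i), its zero set over $\overline{k(C)}$ is a closed cone stable under $\SO(\cH)$. If this cone were nonzero it would contain the isotropic cone, since the quadric is the only closed orbit in $\PP(\cH)$. Then $\Psi$ would divide $Q$. So the zero set is $\{0\}$.

By the Nullstellensatz, the coordinates $w_i$ in our basis satisfy identities $\Delta w_i^m=\sum_{j\le J}h_{ij}\,\partial^jQ$. Here $0\ne\Delta\in A$, and the $h_{ij}$ are forms of degree $m-M$ whose coefficients lie in $A$ and have norm at most one. This gives (ii).
\end{proof}

\subsection{Clusters of Conjugates}

\begin{proof}[Proof of Proposition \ref{different}]
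Let $s$ be a term of the sequence. By Lemma \ref{escape} we may assume that $|\Delta(s)|$ is bounded below. All implied constants will be independent of $s$.

Put $a=z(s)$, and let $a=a_1,\dots,a_e$ be its conjugates over $\breve k$. Define
\[ r=\min(\ord a,1),\qquad \Sigma=\sum_{i=1}^e\min\bigl(\ord(a-a_i),2\bigr). \]
Then $1\le er\le\Sigma$. We write $|\cdot|_r$ and $\|\cdot\|_r$ for supremum norms on $\{\ord z\ge r\}$, and $B$ for the ball $\{\ord(z-a)\ge2\}$.

Choose a nonzero rational class $\lambda\in N(s)$, and put
\[ v=v_\lambda,\qquad \kappa=\log\|v\|_r-\log\|v(a)\|. \]
By (C1) and (C2) we have
\begin{equation}\label{doubling}
\log\|v\|_{r/p}\le\log\|v\|_r+\alpha.
\end{equation}
Since the connection is integral, Taylor's formula shows that $\|v\|$ is constant on $B$.

\medskip\noindent\emph{Step 1: $\kappa\le2\alpha\Sigma$.} The residue field of $W$ is infinite. So there is a $W$-linear combination $\psi$ of the coordinates of $v$ with $|\psi|_r=\|v\|_r$ and $|\psi(a)|=\|v(a)\|$. Let $w_1,\dots,w_m$ be its zeros in $\{\ord z\ge r\}$, with multiplicity. Its Newton polygon and \eqref{doubling} give
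\[ m(r-r/p)\le\log|\psi|_{r/p}-\log|\psi|_r\le\alpha, \]
so $m\le2\alpha/r\le2\alpha e$.

The maximum of $|\psi|$ on $B$ is attained at $a$, so $\ord(a-w_l)\le2$ for all $l$. The zeros of $\psi$ are permuted by the Galois group of $\breve k$, so the same holds with any $a_i$ in place of $a$. Weierstrass preparation, averaged over the conjugates of $a$, gives
\[ \kappa=\sum_l\bigl(\ord(a-w_l)-r\bigr)\le\frac1e\sum_l\sum_i\ord(a_i-w_l). \]
Fix $l$, and let $a_{i_0}$ be a conjugate closest to $w_l$. Then $\ord(a_i-w_l)\le\min(\ord(a_i-a_{i_0}),2)$ for every $i$. The inner sum is therefore at most $\Sigma$, and $\kappa\le m\Sigma/e\le2\alpha\Sigma$.

\medskip\noindent\emph{Step 2: $\Sigma$ is bounded.} The series $\phi=Q(v)$ has coefficients in $\breve k$. By (C3) and Lemma \ref{aux}(i), it vanishes to order at least $\nu$ at $a$, and hence at every $a_i$. So $\phi=P^\nu\phi_1$, where $P=\prod_i(z-a_i)$ and $\phi_1$ is analytic on the open disc. We have $|P|_{r/p}=p^{-er/p}$ and $\sup_B|P|=p^{-\Sigma}$. Also $\Sigma-er/p\ge\Sigma/2$. Thus
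\[ \log\sup_B|\phi|\le-\nu\Sigma/2+\log|\phi|_{r/p}\le-\nu\Sigma/2+M\log\|v\|_{r/p}+O(1). \]
In the other direction, Cauchy's inequality on $B$ and Lemma \ref{aux}(ii) give
\[ \log\sup_B|\phi|\ge\log\max_{j\le J}|\phi^{(j)}(a)|-2J\ge M\log\|v(a)\|-O(1). \]
Combining these with \eqref{doubling} and Step 1, we find
\[ (2\alpha+1)M\Sigma\le\nu\Sigma/2\le M(\kappa+\alpha)+O(1)\le2\alpha M\Sigma+O(1). \]
Hence $\Sigma\le n_0$ for an integer $n_0$ independent of $s$.

\medskip\noindent\emph{Step 3: the different.} At most $n_0$ conjugates satisfy $\ord(a-a_i)\ge2$. So for some $c\in[2,2+n_0^2]$ the interval $[c,c+n_0)$ contains none of the numbers $\ord(a-a_i)$. Consider the cluster of conjugates with $\ord(a-a_i)\ge c+n_0$. Let $n\le n_0$ be its size and $a'$ its average. Since $\ord n<n_0$, we have $\ord(a'-a)>c$.

An automorphism $\gamma$ over $\breve k$ that preserves the cluster fixes $a'$. For any other $\gamma$ we have $\ord(\gamma a'-a')=\ord(\gamma a-a)<c$. It follows that $\breve k(a')$ is a subfield of $\breve k(a)$ of index $n$. Differentiating the minimal polynomial of $a'$ shows that the different of $\breve k(a')/\breve k$ has order at most $\Sigma+n_0c$. The different of an extension of degree $n$ has order at most $1+\ord n$ \cite[Ch.~III, \S6]{Ser}. Therefore $\ord\mathfrak d_s$ is bounded.
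\end{proof}

\section{Classes near the Gauss Point}\label{gausssec}

\subsection{Hodge--Tate Gradings}

Let $\overline A$ be the union of the finite \'etale $A$-algebras in a universal cover, with Galois group $\pi$, and let $A_\infty$ be its completion. The local system $\mathbb V$ is a representation $\rho:\pi\to\mathrm O(V)$ on a $\Q_p$-vector space $V$. Fix a compatible system $T^\flat$ of $p$-power roots of $T$ in $\overline A$, and let $\mathbf t$ be Fontaine's period of $\Q_p(1)$.

By \cite[Thm.~8.8]{Sch}, applied to the analytification of the family \cite{CoT}, the local system $\mathbb V$ is de Rham and is associated to $(\cH,\nabla,F^\bullet)$. By \cite[Cor.~6.15]{Sch}, the sections of $\gr^0\cO\mathbb B_{\mathrm{dR}}$ on the universal cover form the polynomial ring $A_\infty[Y]$, where $Y=(T-[T^\flat])/\mathbf t$. The group $\pi$ acts on $Y$ by invertible affine substitutions. Taking $\gr^0$ of the comparison isomorphism gives a $\pi$-equivariant isometry
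\begin{equation}\label{HT}
V\otimes A_\infty[Y]\;\cong\;\bigoplus_{i=-1}^1\gr^i\cH\otimes_A\mathbf t^{-i}A_\infty[Y].
\end{equation}
Let $\Theta(Y)\in\mathrm{End}(V)\otimes A_\infty[Y]$ be the operator acting by $i$ on the $i$-th summand. It is $\pi$-invariant.

Let $s\in\cC(\Zpb)$, and choose a lift $\tilde s:A_\infty\to\C_p$. Using $\Qpb\subset B_{\mathrm{dR}}^+$, define
\[ y(\tilde s)=\bigl(T(s)-[T^\flat(\tilde s)]\bigr)/\mathbf t\ \bmod \mathrm{Fil}^1\ \in\C_p. \]

\begin{lem}\label{classical}
\begin{itemize}
\item[(i)] If $s$ is a Noether--Lefschetz point, then the value of $\Theta$ at $(\tilde s,y(\tilde s))$ kills a nonzero vector of $V$.
\item[(ii)] We have $\ord y(\tilde s)\ge-\ord\mathfrak d_s-O(1)$.
\end{itemize}
\end{lem}

\begin{proof}
Evaluation at $(\tilde s,y(\tilde s))$ is equivariant for the Galois group of $k(s)$. It therefore turns \eqref{HT} into the Hodge--Tate decomposition of $\mathbb V_s$. The \'etale class of a primitive divisor is fixed by an open subgroup, so by Tate's theorem it lies in the summand with $i=0$. This proves (i).

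For (ii), let $\varpi$ be a uniformizer of $\breve k(s)$, with minimal polynomial $P\in W[x]$. Choose $\tilde\varpi\in A_{\inf}$ lifting $\varpi$, and let $\xi$ generate the kernel of $A_{\inf}\to\cO_{\C_p}$. Then $P(\tilde\varpi)\in\xi A_{\inf}$, and $P(\tilde\varpi)\equiv P'(\varpi)(\tilde\varpi-\varpi)$ modulo $\mathrm{Fil}^2$. Hence, in $\gr^1B_{\mathrm{dR}}$, we have $\tilde\varpi-\varpi\in\mathfrak d_s^{-1}\cO_{\C_p}\xi$.

Write $T(s)=R(\varpi)$ with $R\in W[x]$. Then $R(\tilde\varpi)-T(s)\equiv R'(\varpi)(\tilde\varpi-\varpi)$ modulo $\mathrm{Fil}^2$, while $R(\tilde\varpi)-[T^\flat(\tilde s)]\in\xi A_{\inf}$. So $y(\tilde s)\in\mathfrak d_s^{-1}\cO_{\C_p}\cdot\xi/\mathbf t$.
\end{proof}

\subsection{The Galois Group of the Gauss Point}

Let $\cK$ be the completion of the fraction field of $A$ for the Gauss norm. It is a complete discretely valued field whose residue field has $p$-basis $\{T\}$. Let $\C_\cK$ be a completed algebraic closure, and fix a continuous $A$-algebra map $A_\infty\to\C_\cK$. This gives a homomorphism $G_\cK\to\pi$ from the absolute Galois group of $\cK$.

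Let $\mathbf P\subset\mathrm O(V)$ be the Zariski closure of $\rho(G_\cK)$. For $y\in\C_\cK$, the operator $\Theta(y)$ defines a grading
\[ V\otimes\C_\cK=V^{-1}(y)\oplus V^0(y)\oplus V^1(y), \]
in which $\dim V^{-1}(y)=g$ and $V^0(y)$ is nondegenerate.

\begin{lem}\label{parabolic}
For every $y\in\C_\cK$, the algebra $\Lie\mathbf P\otimes\C_\cK$ contains all elements of $\so(V)\otimes\C_\cK$ of degree $-1$ for this grading.
\end{lem}

\begin{proof}
We use the theory of de Rham representations of $G_\cK$ \cite[\S2]{Bri}. Its period ring receives a map from the ring of sections of $\cO\mathbb B_{\mathrm{dR}}$ on the universal cover, compatible with filtrations, connections and Galois actions. So $V$ is a de Rham representation of $G_\cK$, with $D_{\mathrm{dR}}(V)=\cH\otimes\cK$. Subrepresentations of tensor constructions on $V$ are again de Rham, and their modules carry the induced connections and filtrations.

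By Chevalley's theorem, $\mathbf P$ is the stabilizer of a line $\ell$ in a tensor construction on $V$. Then $D_{\mathrm{dR}}(\ell)$ is a horizontal line in the corresponding space $\mathcal T\otimes\cK$. Let $j$ be the largest index with $D_{\mathrm{dR}}(\ell)\subset F^j$. By Lemma \ref{horiz}(ii) we have $\so(\cH)D_{\mathrm{dR}}(\ell)\subset F^j$. So $\gr^{-1}\so(\cH)$ kills the line $\gr^jD_{\mathrm{dR}}(\ell)$.

The isomorphism \eqref{HT}, evaluated at $y$, identifies this line with $\ell$ over $\C_\cK$. Hence the elements of degree $-1$ kill $\ell$, and so they lie in $\Lie\mathbf P\otimes\C_\cK$.
\end{proof}

\begin{prop}\label{kleiman}
There is no pair $(y,v)$ with $y\in\C_\cK$, $0\neq v\in V$ and $\Theta(y)v=0$.
\end{prop}

\begin{proof}
Suppose that $(y,v)$ is such a pair, so that $Y-y$ divides the polynomial $\Theta(Y)v$. Apply $\gamma\in G_\cK$. Since $\Theta$ is invariant and $v$ is $\Q_p$-rational, the linear polynomial $\gamma(Y-y)$ divides $\Theta(Y)\rho(\gamma)v$. So each $\rho(\gamma)v$ lies in $V^0(y')$ for some $y'$.

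These vectors are Zariski dense in the orbit $O=\mathbf P\cdot v$, taken over $\C_\cK$. Therefore the variety $\{(y',w)\in\mathbb A^1\times O: w\in V^0(y')\}$ has dimension at least $\dim O$. It follows that for some $y'$ the intersection $O\cap V^0(y')$ is nonempty, of dimension at least $\dim O-1$.

Let $w$ be any point of this intersection. For $w'\in V^0(y')$ and $x\in V^{-1}(y')$, the element $w'\wedge x\in\so(V)$ has degree $-1$ and sends $w$ to $\Psi(w',w)x$. By Lemma \ref{parabolic} and the nondegeneracy of $V^0(y')$, we get $T_wO\supset V^{-1}(y')$. So $T_wO\cap V^0(y')$ has codimension at least $g\ge2$ in $T_wO$. As $O$ is smooth and equidimensional, this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{compact}}

Suppose that $(s_i)$ is an escaping sequence of Noether--Lefschetz points, and choose lifts $\tilde s_i$. By Proposition \ref{different} and Lemma \ref{classical}, the numbers $y_i=y(\tilde s_i)$ are bounded, and $\Theta(\tilde s_i,y_i)$ kills a vector $v_i$ in the unit sphere of $V$.

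Fix a nonprincipal ultrafilter. Let $\Omega$ be the ring of bounded sequences in $\C_p$ modulo those that tend to zero along it. This is a complete algebraically closed field. The $\tilde s_i$ define a continuous map $A_\infty\to\Omega$, which by Lemma \ref{escape} induces the Gauss norm on $A$. It therefore factors through a copy of $\C_\cK$ inside $\Omega$.

The $y_i$ define an element $y\in\Omega$. By compactness, the $v_i$ converge along the ultrafilter to a nonzero $v\in V$. In the limit we get $\Theta(y)v=0$. The coordinates of $\Theta(Y)v$ are polynomials over the algebraically closed field $\C_\cK$ with a common zero in $\Omega$, so they have a common zero in $\C_\cK$. This contradicts Proposition \ref{kleiman}, and proves the first assertion.

For the second assertion, fix a closed subdisc of the residue disc of $\bar s$. Let $\lambda$ range over the unit sphere in the primitive part of $\NS(X_{\bar s})\otimes\Q_p$. By Lemma \ref{horiz}(ii), some coordinate of $v_\lambda\bmod F^0$ is not identically zero. The number of zeros of this coordinate in the closed subdisc is unchanged when $\lambda$ is moved slightly. By compactness, the number of zeros of $v_\lambda\bmod F^0$ there is bounded independently of $\lambda$.

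By (C2) and (C3), the Noether--Lefschetz points in the subdisc thus have bounded degree over $\Q_p$. Since $\Q_p$ has finitely many extensions of each degree, the theorem follows. \qed

\section{Finiteness in a Residue Disc}

\subsection{A Consequence of Ax--Schanuel}

We use the following theorem \cite[Thm.~A]{BCFN}. Consider a flat algebraic principal $H$-bundle on a smooth complex variety $Z$, with $H$ semisimple and equal to the differential Galois group. Let $\mathcal Y$ be an irreducible subvariety of its total space, and let $\mathcal V$ be an irreducible analytic subset of the intersection of $\mathcal Y$ with a horizontal leaf. If the projection of $\mathcal V$ is Zariski dense in $Z$, then $\dim\mathcal Y\ge\dim\mathcal V+\dim H$.

\begin{lem}\label{AS}
Let $C_1,\dots,C_n$ be complex curves carrying families that satisfy (a) and (b) with the same $b$. Let $z_j:\mathrm{Spf}\,\C[[x_1,\dots,x_m]]\to C_j$ be nonconstant formal maps, and let $\Pi_j$ be the matrix of parallel transport along $z_j$ from the closed point. Suppose that the field generated by the $z_j$ and $\Pi_j$ has transcendence degree at most $n\dim\SO_b$. Then for some $i\neq j$ the map $(z_i,z_j)$ factors through a special correspondence.
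\end{lem}

\begin{proof}
Suppose not, and let $Z\subset\prod_jC_j$ be the Zariski closure of $(z_j)_j$. The Lie algebra of the monodromy group of the smooth locus of $Z$ surjects onto each factor and each pair of factors of $\so_b^n$. Since $\so_b$ is simple, Goursat's lemma shows that it is all of $\so_b^n$.

Let $\mathcal Y$ be the Zariski closure of $(z_j,\Pi_j)_j$ in the product of the bundles of orthonormal frames. This formal map is horizontal. It therefore factors through an irreducible component $\mathcal V$ of the germ of the intersection of $\mathcal Y$ with a leaf. The component $\mathcal V$ has positive dimension, and its projection is Zariski dense in $Z$.

Apply the theorem above over a finite \'etale cover of the smooth locus of $Z$, on which the Galois group is $\SO_b^n$. It gives $\dim\mathcal Y\ge1+n\dim\SO_b$, contrary to the hypothesis.
\end{proof}

The statement of the lemma is algebraic, so it also holds over $\C_p\cong\C$.

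\subsection{Proof of Theorem \ref{criterion}}

Each $\tau_j$ carries our family to a conjugate good family. It induces a $\Qpb$-linear isomorphism $N(\bar s)\to N(\tau_j\bar s)$, by acting on the N\'eron--Severi factor only, and this isomorphism carries $N(s)$ to $N(\tau_js)$. For $\lambda\in E$, let $v_{j,\lambda}$ be the horizontal section attached to the image of $\lambda$.

For each $s\in S$ choose a nonzero $\lambda_s\in N(s)\cap E$, and fix a basis of $E$. After rescaling and passing to an infinite subset of $S$, we may assume that a fixed coordinate of $\lambda_s$ equals $1$ and that the others are integral. By Theorem \ref{compact}, the points $s$ lie in a closed subdisc. So the points $(\tau_1s,\dots,\tau_ns,\lambda_s)$ lie in a closed polydisc over $\C_p$ of dimension $n+\dim E-1$.

The algebra of this polydisc is Noetherian. Hence there is a minimal closed analytic subset $\mathcal A$ containing infinitely many of these points, and it is irreducible. Each coordinate $z_j$ is nonconstant on $\mathcal A$. By (C3) and minimality, the conditions
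\begin{equation}\label{incidence}
v_{j,\lambda}(z_j)\in F^0\qquad(1\le j\le n)
\end{equation}
hold identically on $\mathcal A$.

Expand the functions on $\mathcal A$ in formal coordinates at a smooth point; this map is injective. Then $v_{j,\lambda}(z_j)=\Pi_jw_j$, where the nonzero vector $w_j$ depends linearly on $\lambda$.

The $\SO_b$-orbit of a nonzero vector is a level set of $\Psi$, with the origin removed. Since $\Psi|_{F^0}\ne0$, this orbit meets $F^0$ in codimension $g$. So for given $z_j$ and $\lambda$, the condition \eqref{incidence} has codimension $g$ in the variable $\Pi_j$. The field generated by $\lambda$, the $z_j$ and the $\Pi_j$ therefore has transcendence degree at most
\[ (\dim E-1)+n+n(\dim\SO_b-g)\le n\dim\SO_b. \]
By Lemma \ref{AS}, some projection $(z_i,z_j)$ maps $\mathcal A$ into a special correspondence. \qed

\section{Applications}

Fix $d\ge5$. The discriminant $\delta(t_0,t_1)$ of the surface $t_0F+t_1G$ is a binary form of degree $4(d-1)^3$. Let $\mathfrak D(F,G)$ be the discriminant of this binary form. It is an integer polynomial of degree at most $32d^6$. It is nonzero modulo every odd prime, by Bertini's theorem and the geometric irreducibility of the discriminant of surfaces modulo that prime \cite[Prop.~2.12]{Sai}. Let $\mathcal P=\{\mathfrak D\neq0\}$ be the space of Lefschetz pencils.

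\subsection{Good Models of Pencils}\label{modelsec}

Consider a pencil over $\cO_k$ for which $\mathfrak D$ is a unit. After enlarging $k$, the roots of $\delta$ are disjoint sections of $\PP^1_{\cO_k}$. Each singular member modulo $p$ has a single nondegenerate double point, at which the total space is regular \cite[Thm.~1.1]{PS}. Near this point the family is \'etale locally $x_1^2+x_2^2+x_3^2=t-t_0$, where $t_0$ is a root of $\delta$.

Let $\cC\to\PP^1$ be the double cover branched along $\delta$. It is smooth and proper over $\cO_k$. The pulled-back family is singular along disjoint sections, near which it is \'etale locally $x_1x_2=x_3x_4$. Enlarge $k$ again, so that the two rulings at each section are rational, and choose one of the two small resolutions at each. These glue to a smooth proper algebraic space $\cX\to\cC$ (cf.\ \cite{Art}). Its fibres are the minimal resolutions of the members of the pencil.

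The geometric monodromy is Zariski dense in the orthogonal group \cite[\S4.4]{Del}. So, with the line bundle $\cO(1)$, we have a good family.

\begin{proof}[Proof of Corollary \ref{everypencil}]
A transcendental parameter is a geometric generic point of $\PP^1$, and has no primitive divisor classes by Definition \ref{good}(b). So the locus consists of algebraic points. Since $\cC$ is proper, each of them lifts to a Noether--Lefschetz point in $\cC(\Zpb)$. Now apply Theorem \ref{compact}.
\end{proof}

\subsection{Correspondences between Pencils}\label{corrsec}

By a special correspondence between two pencils we mean one between their loci of smooth members. Every special correspondence between the double covers of \S\ref{modelsec} projects to one.

\begin{prop}\label{generic}
There are dense open subsets $\mathcal U_1\subset\mathcal P$ and $\mathcal U_2\subset\mathcal P\times\mathcal P$, defined over $\Q$, with the following properties. The only special correspondence of a pencil in $\mathcal U_1$ with itself is the diagonal. There is no special correspondence between the two pencils of a pair in $\mathcal U_2$.
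\end{prop}

\begin{proof}
Call two smooth complex surfaces of degree $d$ \emph{related} if the rational Lie algebras $\so(H^2_{\mathrm{prim}})$ are isomorphic compatibly with their Hodge structures. By infinitesimal Torelli \cite[Ch.~6]{Voi}, the fibres of the local period map on $|\cO(d)|$ have dimension $\dim\mathrm{PGL}_4=15$. So the surfaces related to a given one form a countable union of locally closed analytic sets of dimension at most $15$. On the other hand, $\dim|\cO(d)|\ge55$.

Let $\Gamma$ be a special correspondence. By Goursat's lemma, the two local systems of Lie algebras $\so$ become isomorphic over $\C$ on a finite cover of the normalization of $\Gamma$. They are absolutely irreducible. So the flat homomorphisms between them form a rational line, which has Hodge type $(0,0)$ by the theorem of the fixed part. The Lie algebra isomorphism lies on this rational line, since compatibility with brackets determines its scalar. We draw two conclusions.
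\begin{itemize}
\item[(1)] The two surfaces at any point of $\Gamma$ are related.
\item[(2)] Locally on $\Gamma$ there is a flat complex isometry between their primitive cohomologies which preserves $F^1$. Indeed $b\ne8$, so the Lie algebra isomorphism is induced by an isometry, and it matches the two grading elements.
\end{itemize}

Let $\mathcal B$ be either $\mathcal P\times\mathcal P$ or its diagonal. For $\beta\in\mathcal B$, write $X_t$ and $X'_{t'}$ for the members of the two pencils. For $m\ge1$, let $J_m$ be the set of tuples $(\beta,t,t',\iota,u)$ such that:
\begin{itemize}
\item $t,t'\in\C$, the surfaces $X_t$ and $X'_{t'}$ are smooth, and $t\ne t'$ in the diagonal case;
\item $\iota$ is an isometry between their primitive de Rham cohomologies, and $u\in x\C[x]/(x^{m+1})$;
\item modulo $x^{m+1}$, the parallel extension of $\iota$ carries $F^1$ at $t+x$ to $F^1$ at $t'+u(x)$.
\end{itemize}
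The Taylor coefficients of parallel transport are algebraic functions of the base point \cite[\S3]{Urb}. So the $J_m$ form an inverse system of algebraic varieties.

We claim that some $J_m$ has non-dense image in $\mathcal B\times\mathbb A^1$. Otherwise a very general $(\beta,t)$ has nonempty fibre in every $J_m$. An inverse system of nonempty complex varieties has nonempty limit, by constructibility and the uncountability of $\C$. We thus obtain $t'$, $\iota$ and a formal series $u$ that match $F^1$ to all orders. The series $u$ is nonzero, since $F^1$ is not horizontal.

Matching $F^1$ imposes at least two conditions on the pair of transport matrices. So these matrices, together with the two parameters, generate a field of transcendence degree at most $2\dim\SO_b$. Lemma \ref{AS} gives a special correspondence through $(t,t')$, and by (1) the surfaces $X_t$ and $X'_{t'}$ are related.

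Now fix a very general $X_t$, and let the remaining data vary. The first pencil is then a very general line through $X_t$, and in the non-diagonal case the second is a very general line. By the dimension count above, such lines can be chosen to contain no surface related to $X_t$, apart from $X_t$ itself on the first line. This contradiction proves the claim.

So the image of some $J_m$ lies in a hypersurface $\{h(\beta,t)=0\}$. Suppose that $\beta$ admits a special correspondence, other than the diagonal in the diagonal case. By (2), the point $(\beta,t)$ lies in the image of $J_m$ for all but finitely many $t$, so $h(\beta,\cdot)$ vanishes identically. Hence the set of such $\beta$ is not Zariski dense. It is stable under $\mathrm{Aut}(\C)$, and we take the complement of its closure.
\end{proof}

\subsection{Pencils over Number Fields}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\ell$ be a pencil over $K$ such that $(\tau\ell,\tau'\ell)\in\mathcal U_2$ for all distinct embeddings $\tau,\tau'$ of $K$ in $\C$. The conjugates of the coefficients of $\ell$ are independent linear coordinates on the complexification of our rational vector space. So this condition holds outside the zero set of a nonzero polynomial.

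By Chebotarev's theorem, $K$ has infinitely many primes of residue degree at least $n_d$. Choose one that is odd and unramified, and at which $\ell$ has Lefschetz reduction. Use it to embed $K$ in $\Qpb$, and form the good family of \S\ref{modelsec}. There are $\tau_1,\dots,\tau_{n_d}\in\Gal(\Qpb/\Q_p)$ with distinct restrictions to $K$.

Suppose that the Noether--Lefschetz locus is infinite. By Theorem \ref{compact}, infinitely many of its points lift to the residue disc of a single $\bar s$. Take $E=N(\bar s)$, so that $\dim E\le b\le n_d(g-1)+1$. Theorem \ref{criterion} gives a special correspondence between two distinct conjugates of $\ell$. This contradicts the choice of $\ell$.
\end{proof}

\subsection{Pencils over the Rationals}\label{Qsec}

\begin{proof}[Proof of Corollary \ref{overQ}]
Suppose that the locus is infinite. By Theorem \ref{compact}, we can find infinitely many of its points $t$ that generate the same finite extension $L/\Q_p$, and whose lifts $s\in\cC(\Zpb)$ have the same reduction $\bar s$. Let $n=[L:\Q_p]$, and let $f\le n$ be the residue degree of $L$. Let $\bar t\in\PP^1(\F_{p^f})$ be the image of $\bar s$.

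We claim that there is a subspace $E\subset N(\bar s)$, of dimension at most $n(g-1)+1$, which meets $N(s)$ nontrivially for infinitely many of these $s$. If $n\ge n_d$ we take $E=N(\bar s)$.

Suppose that $n<n_d$. The surface $X_{\bar s}$ is the minimal resolution of $X_{\bar t}$. Let $\varepsilon\in N(\bar s)$ be the class of the exceptional curve, or zero if $X_{\bar t}$ is smooth. The specialization map $N(s)\to N(\bar s)/\langle\varepsilon\rangle$ is computed by taking closures of divisors in the original pencil and restricting them to the smooth locus of $X_{\bar t}$. It is therefore equivariant for $\Gal(\Qpb/L)$, and its image is stable under the $p^f$-Frobenius. Either this image is zero, in which case $N(s)=\langle\varepsilon\rangle$, or it contains an eigenvector.

In both cases $N(s)$ meets $E_\zeta+\langle\varepsilon\rangle$ nontrivially, for one of the finitely many Frobenius eigenspaces $E_\zeta\subset N(\bar s)$. This subspace has dimension at most $f(g-1)+1$, which proves the claim.

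Apply Theorem \ref{criterion}, with $\tau_1,\dots,\tau_n$ extending the $n$ embeddings of $L$. The resulting correspondence must project to the diagonal. So $\tau_it=\tau_jt$ for some $i\neq j$, which is impossible because $t$ generates $L$.
\end{proof}

\begin{lem}\label{random}
Let $d$ be sufficiently large, and let $p$ be a prime in $[d^7,2d^7]$. Then at least half of the pairs $(F,G)$ over $\F_p$ satisfy the two hypotheses at $p$ in Corollary \ref{overQ}.
\end{lem}

\begin{proof}
Choose $(F,G)$ uniformly at random. All implied constants below are absolute. The probability that $\mathfrak D(F,G)=0$ is at most $32d^6/p\le32/d$.

Suppose that $\mathfrak D(F,G)\ne0$. We have $n_d=7$, so let $q=p^f$ with $f\le6$, and let $\bar t\in\PP^1(\F_q)$. The minimal resolution of $X_{\bar t}$ has $b_1=b_3=0$ and $b_2=b+1$. The Frobenius eigenvalues $\omega_1,\dots,\omega_{b+1}$ on its $H^2(1)$ have absolute value one, and the trace formula gives
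\[ \theta_j:=\sum_i\omega_i^j=\frac{\#X_{\bar t}(\F_{q^j})-q^{2j}}{q^j}+O(1). \]
Suppose that an eigenvalue $\zeta$ has multiplicity at least $g$. The Fej\'er kernel $\sum_{|j|\le6}(1-|j|/7)\omega^j$ is nonnegative on the unit circle and equals $7$ at $\omega=1$. Summing it over the numbers $\omega_i/\zeta$ gives
\[ 7g\le b+1+6\max_{1\le j\le6}|\theta_j|. \]
Since $7g-b\sim d^3/6$, it follows for large $d$ that
\begin{equation}\label{deviation}
\bigl|\#X_{\bar t}(\F_{q^j})-q^{2j}\bigr|\ge d^3q^j/50\quad\text{for some } 1\le j\le6.
\end{equation}

It remains to show that \eqref{deviation} is unlikely. Fix $f$, $\bar t$ and $j$, and write $R=q^j=p^h$, so that $h\le36$. We have $\#X_{\bar t}(\F_R)=\sum_xZ_x$, where $x$ runs over the closed points of $\PP^3_{\F_p}$ of degree dividing $h$. Here $Z_x\in[0,36]$ counts the geometric points above $x$ that lie on $X_{\bar t}$.

Forms of degree $d$ surject onto the functions on any finite subscheme of length at most $d+1$. So any $16$ of the $Z_x$ are independent once $d\ge16\cdot36$.

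A point that generates $\F_R$ lies on $X_{\bar t}$ with probability $1/R$. A point that generates a proper subfield $\F_{p^e}$ does so with probability at most $p^{-e}$, and $p^{2e}\le R$. Hence $\sum_xZ_x$ has mean $R^2+O(R)$. The variances of the $Z_x$ add up to $O(R^2)$, so expanding the sixteenth central moment shows that it is $O(R^{16})$.

By Markov's inequality, \eqref{deviation} has probability $O(d^{-48})$ for our fixed $f$, $\bar t$ and $j$. There are $O(p^6)=O(d^{42})$ such triples. So with probability $1-O(1/d)$ the reduction is Lefschetz and all the multiplicities are at most $g-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
For large $d$ the interval $[d^7,2d^7]$ contains at least $d^6$ primes. By Lemma \ref{random} and the Chinese remainder theorem, the integral pairs $(F,G)$ that fail the hypotheses of Corollary \ref{overQ} at all of these primes have density at most $2^{-d^6}$. The pairs outside $\mathcal U_1$ have density zero. Corollary \ref{overQ} applies to every other pair.
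\end{proof}

\end{document}
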